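\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\ph}{\varphi}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\begin{abstract}
We show that in infinitely many even dimensions the logarithm of the determinant of the conformal Laplacian is unbounded above and below on the metrics of fixed volume in every conformal class. This holds on closed manifolds, and on manifolds with boundary under the Dirichlet or conformal Robin condition. In particular, Branson's conjecture that the round sphere extremises this determinant is false. So is any higher-dimensional Chang-Qing inequality for the determinant, whatever $T$-curvature is used. The proof combines a trace formula for radial heat coefficients with Pringsheim's theorem. A complex closed geodesic of one explicit conformal factor forces the coefficients to change sign.
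\end{abstract}

\title[Determinants and Branson's conjecture]{Conformal boundary problems, determinants, and the failure of Branson's conjecture for the Yamabe operator}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The determinant of the conformal Laplacian, or Yamabe operator, $Y$ is a global spectral invariant whose conformal variation is local. The resulting Polyakov formulae are a source of Branson's $Q$-curvature \cite{BO,Br}. On four-manifolds with boundary they led Chang and Qing to their third-order boundary operator and its $T$-curvature \cite{BG,CQ}. In both settings the aim was to find extremal metrics. Gover and Peterson have since constructed analogues of the Chang-Qing pair in every even dimension \cite{GP}. Here we ask whether the extremal theory itself continues to higher dimensions.

Throughout, $(M,g)$ is a compact Riemannian manifold of even dimension $n$. If it has a boundary, we impose the Dirichlet or the conformal Robin condition. Laplacians are nonnegative, and $\det Y$ is the zeta-regularised product of the absolute values of the nonzero eigenvalues.

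\begin{problem}\label{prob}
{\it Is $(-1)^{n/2}\log\det Y$ bounded below on the conformal metrics that have the volume of $g$ and agree with $g$ near $\partial M$? On the standard conformal sphere, is it minimised by the round metrics?}
\end{problem}

On the sphere the answer is yes for $n=2$, $4$, and $6$, by work of Onofri \cite{On}, Branson-Chang-Yang \cite{BCY}, and Branson \cite{Br}, respectively. Branson conjectured that it is yes for all even $n$; see \cite{Br} and \cite[Conjecture~1.6]{Mo}. (The conjecture has a second half, for the Dirac operator, which we do not discuss.) M\o ller, building on work of Okikiolu, showed that the round metric is a local extremum up to finitely many directions \cite{Mo}. To our knowledge no case $n\geq8$ has been decided. The closest negative result is that of Gursky and Malchiodi \cite{GM}. They used an explicit Polyakov formula to show that the log-determinant of the Paneitz operator on a four-manifold is unbounded in both directions.

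Our main result is as follows.

\begin{theorem}\label{main}
For infinitely many even $n$ the following holds. Let $(M^n,g)$ and a nonempty open subset $O$ of its interior be given. Then there are uniformly bounded functions $\omega_j^\pm\in C_c^\infty(O)$ such that the metrics $g_j^\pm=e^{2\omega_j^\pm}g$ have the volume of $g$ and
\[
\log\det Y_{g_j^\pm}\longrightarrow\pm\infty .
\]
\end{theorem}

\begin{corollary}\label{cor}
In these dimensions Branson's conjecture for the Yamabe operator is false. If $\partial M\neq\emptyset$, then $\log\det Y$ remains unbounded in both directions after adding any functional of the volume and of the jet of the metric along $\partial M$.
\end{corollary}

The counterexamples come from a single function,
\begin{equation}\label{V}
V(z)=z+a+\frac{c}{(1+z)^2},\qquad a=0.81,\quad c=0.04805 .
\end{equation}
We view $V$ as a function on $\R^q$ by setting $z=|x|^2$. For a positive function $W$ on $\R^q$, let $a_j(W)\,dx$ be the coefficient of $\tau^{(j-q)/2}$ in the diagonal of $\exp(-\tau W^{-1}\Delta)$. For even $q\geq4$ and even $d\geq2$, put
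\begin{equation}\label{I}
I_{q,d}=(-1)^{(q+d)/2}\,\Gamma(d/2)\int_0^\infty\frac{d\mu}{\mu}\int_{\R^q}a_{q+d}(1+\mu V)\,dx .
\end{equation}
In Section~\ref{red} we reduce Theorem~\ref{main} to the following statement.

\begin{theorem}\label{sign}
For infinitely many even $d$ there is an even $q\geq4$ with $I_{q,d}<0$.
\end{theorem}

To prove this we form a power series $G(s)$ whose coefficients are positive combinations of the $I_{q,d}$. We show that $G$ continues analytically along the real interval $[0,S)$, where $S=\pi\sqrt a$. On the other hand, $V$ has a complex zero $z_0$ with $|z_0|<a$. The circles $|x|^2=z_0$ are complex closed geodesics of $(1+\mu V)|dx|^2$ for one value of $\mu$, and they prevent $G$ from being holomorphic in the disc $|s|<S$. By Pringsheim's theorem, $G$ has infinitely many negative coefficients.

Section~\ref{factor} gives the properties of $V$ that we need. Section~\ref{jost} proves a trace formula of Buslaev-Faddeev type \cite{BF}, with the angular momentum made complex as in Regge's theory \cite{Re}. Section~\ref{gen} treats $G$. One elementary numerical estimate is deferred to Appendix~\ref{app}.

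\section{Reduction to radial heat coefficients}\label{red}

\begin{proposition}\label{reduction}
If $I_{q,d}<0$, then the conclusion of Theorem~\ref{main} holds in dimension $n=q+d$.
\end{proposition}

\begin{proof}
For a positive function $W$ on a flat $n$-torus, let $\mathcal F(W)$ be the local part of $\log\det Y$ for the metric $W|dx|^2$. The operator $Y$ is conjugate to $W^{-1}\Delta$, so the Polyakov formula \cite{BO,Br} reads
\[
\delta\mathcal F=-\int\frac{\delta W}{W}\,a_n(W),\qquad \mathcal F(1)=0 .
\]
Moreover $\int a_n(W)=0$, since this integral is conformally invariant. We first show that $\mathcal F$ takes both signs.

For $W=1+\ep\cos x_1$, Duhamel's formula gives
\[
a_n(W)=-\ep\cos x_1\,\frac{(-4\pi)^{-n/2}}{(n/2)!}\int_0^1(\tau-\tau^2)^{n/2}d\tau+O(\ep^2).
\]
Thus $(-1)^{n/2}\mathcal F(W)>0$ for small $\ep\neq0$.

Now let $W$ depend only on $x\in\R^q$ and be constant outside a compact set. We place it on a large torus. Let $r(W)$ be the term with $n$ derivatives in the diagonal of $(\Delta+W)^{-1}$ on $\R^q$. Then $Wr(W)$ is $\Gamma(d/2+1)$ times the $q$-dimensional $a_n(W)$. Integrating out the other $d$ frequencies shows that the $n$-dimensional $a_n(W)$ is a positive multiple of $W\int_0^\infty s^{d/2-1}r(W+s)\,ds$. Hence
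\[
\mathcal F(W)=C\iint s^{d/2}\,r(W+s)\,dx\,ds,\qquad
0=\iint s^{d/2-1}\,W\,r(W+s)\,dx\,ds
\]
with $C>0$. The first identity comes from the path $W+s$, and the second from $\int a_n=0$. Combine them and put $\mu=1/s$. This shows that $(-1)^{n/2}\mathcal F(W)$ is a positive multiple of \eqref{I}, with $W$ in place of $V$.

Take $W=\chi(x/\rho)V+(1-\chi(x/\rho))\rho^2$, where $\chi$ is a cutoff function. The density $a_n(1+\mu W)$ is $(1+\mu W)^{-d/2}$ times a polynomial of weight $n$ in the derivatives of $\log(1+\mu W)$. So, uniformly in $\rho\geq1$, it is bounded by a multiple of
\[
\min(1,\mu\langle x\rangle^2)\,(1+\mu)^{-d/2}\,\langle x\rangle^{-n},\qquad \langle x\rangle=1+|x| .
\]
By dominated convergence, $(-1)^{n/2}\mathcal F(W)<0$ for large $\rho$.

Finally, let $W=e^{2\psi}$ be either of these periodic functions. In normal coordinates on a small ball in $O$, put $\omega_j(x)=\chi(x)\psi(jx)$, where now $\chi$ is supported in the ball and equals $1$ on most of it. Apply the Polyakov formula along $e^{2\tau\omega_j}g$, $0\le\tau\le1$. There are no boundary terms, and the kernel contributes $O(\sup|\omega_j|)$. So $\log\det Y$ changes by $(C'+o(1))j^n$. Here $C'$ has the sign of $\mathcal F(W)$ if the ball, and the proportion of it on which $\chi\neq1$, are small enough. We restore the volume by adding a bounded multiple of a fixed function supported elsewhere in $O$. This changes $\log\det Y$ by $O(1)$.
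\end{proof}

\section{The conformal factor}\label{factor}

\subsection{The complex zero}
We have $(1+z)^2V=(z^2+1.5z+0.655)(z+1.31)$. Put $\eta=\sqrt{37}/20$ and
\[
z_0=-\tfrac34+i\eta,\qquad \theta=\arg z_0,\qquad
\mu_0=-\frac1{z_0V'(z_0)}=\frac{31}{62.53-17i\eta}.
\]
Then $V(z_0)=0$, $\theta\approx157.9^\circ$, and $\arg\mu_0\approx4.7^\circ$. Since $0.655<a^2$,
\begin{equation}\label{z0}
\pi|z_0|^{1/2}<S=0.9\pi,\qquad \pi\sqrt{-z_0}=2.7739\ldots-0.5410\ldots i .
\end{equation}

\begin{lemma}\label{ray}
We have $\Im(\mu_0V)>0$ on the sector $0\le\arg z\le\theta$, except at $z_0$. Along the ray through $z_0$, this function vanishes there to exactly second order.
\end{lemma}

\begin{proof}
For $s\geq0$, expansion shows that $|1+sz_0|^4\Im(\mu_0V(sz_0))$ is a positive multiple of
\[
(1-s)^2\big(14.58685+s\,(30.409292-49.19629675\,s+21.3568645\,s^2)\big).
\]
The quadratic has negative discriminant. The claim is clear on the positive axis, and the maximum principle gives the rest.
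\end{proof}

\subsection{A period inequality}
From now on $z=e^{2t}$ and $F=z(1+\mu V(z))$. Let $\mu>0$ and $\nu\geq0$ be given, and put
\[
E=1+a\mu,\qquad \ph(x)=Ex-\mu x^2,\qquad b(x)=\frac{c\mu x}{(1-x)^2}-\nu^2 .
\]
The function $R=\nu^2+F$ satisfies $R(-x)=-\ph(x)-b(x)$. The key point is the symmetry $b(1/x)=b(x)$. Define
\begin{equation}\label{Sigma}
\Sigma=\frac{\pi E}{2\sqrt\mu}+\int_0^1\Big(\sqrt{(\ph(x)+b(x))_+}-\sqrt{(\ph(1/x)+b(x))_+}\Big)\frac{dx}x .
\end{equation}
For $\mu=0$ put $\Sigma=\pi\nu+2\int_0^1\sqrt{(x-\nu^2)_+}\,dx/x$.

\begin{lemma}\label{period}
For all $\mu,\nu\geq0$ we have $\Sigma\geq S$.
\end{lemma}

\begin{proof}
If $E\le2\mu$, then $\ph(x)\geq\ph(1/x)$ on $(0,1)$, and so $\Sigma\geq\pi E/(2\sqrt\mu)\geq\pi\sqrt a$.

Suppose that $E>2\mu>0$. Then $\ph$ and $b$ increase on $(0,1)$. There is an $x'$ such that $\ph(1/x)\geq\ph(x)$ exactly when $x\geq x'$. Let $x''$ be the zero of $\ph+b$, and let $\xi=\max(x',x'')$. We claim that the integrand in \eqref{Sigma} does not increase when $b$ is replaced by the constant $-\ph(\xi)$.
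\begin{itemize}
\item For $x>\xi$, the integrand is an increasing function of $b\geq-\ph(x)$, and $b(x)\geq-\ph(\xi)\geq-\ph(x)$.
\item For $x<\xi=x''$, the first root is zero before and after the replacement, and $b$ is raised.
\item For $x<\xi=x'$, the integrand is nonnegative before the replacement and nonpositive after it.
\end{itemize}
Since $\int_0^\infty\sqrt{(\ph-\ph(\xi))_+}\,dx/x=\pi E/(2\sqrt\mu)-\pi\sqrt{\ph(\xi)}$, it follows that
\[
\Sigma\geq\pi\sqrt{\ph(\xi)}+2\int_\xi^1\sqrt{\ph(x)-\ph(\xi)}\,\frac{dx}x .
\]
For fixed $\xi$ the right-hand side is concave in $\mu$, so it suffices to bound it at $E=2\mu$ and at $\mu=0$. In the first case $\ph(x)\geq\ph(1/x)$, so it is at least $\pi E/(2\sqrt\mu)$. In the second, with $\xi=\cos^2\alpha$, it equals $(\pi-4\alpha)\cos\alpha+4\sin\alpha$. This has minimum $2\sqrt2>S$, which also settles the case $\mu=0$ of the lemma.
\end{proof}

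The number $\Sigma$ has a geometric meaning. Let $z_1\in(-1,0]$ be the largest real zero of $R$ when $\mu>0$, and let $z_1=-\nu^2$ when $\mu=0$. Let $w=\int\sqrt R\,dt$ be real and increasing for $z>0$. Put $h=(\pi\nu+\Sigma)/4$.

\begin{lemma}\label{strip}
There is a domain $\Omega$ in the upper half of the $z$-plane, adjacent to the positive axis, which $w$ maps conformally onto the strip $0<\Im w<h$. Here, if $h>\pi\nu/2$, the quadrant $\Re w\le\Re w(z_1)$, $\Im w\geq\pi\nu/2$ is to be removed from the strip. Its edges then correspond to an interval in $[-1,0)$, and $z_1$ is a simple zero.
\end{lemma}

\begin{proof}
The case $\mu=0$ is explicit, so let $\mu>0$. Then $R$ has four zeros, with at least one real zero on each side of $-1$. Suppose first that it has a zero $z_2$ with $\Im z_2>0$.

Follow $v=\Im w$ once round the boundary of the upper half-plane, starting from the positive axis and indenting at $0$ and $-1$. It rises by $\pi\nu/2$ round the origin. It then rises to $+\infty$ on the interval to the right of $-1$ where $R<0$, and falls on the corresponding interval to the left. By the symmetry of $b$, the net change on these two intervals is half the integral in \eqref{Sigma}. On a large semicircle $\sqrt R\approx-\sqrt\mu\,z-E/(2\sqrt\mu)$. So there $v$ falls and then rises, with net change $\pi E/(4\sqrt\mu)$. The final value is $2h$. We have encircled a single branch point, so $v(z_2)=h$.

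The function $|v-h|$ is single-valued and subharmonic, and it is positive on exactly three arcs of the boundary. By the maximum principle, each component of $\{v\neq h\}$ abuts one of these arcs, and the three sectors at $z_2$ lie in different components. So the component $\Omega$ adjacent to the positive axis abuts only one arc. The boundary correspondence gives the claim.

If all the zeros are real, then three lie on one side of $-1$, and two of these bound an interval on which $R\geq0$. This interval plays the role of $z_2$, and the argument is the same.
\end{proof}

\section{Jost functions and a trace formula}\label{jost}

\subsection{Preliminary work}
Separating variables in $\Delta-\la^2(1+\mu V)$ on $\R^q$ gives
\begin{equation}\label{ode}
u''=Qu,\qquad Q=k^2-\la^2F ,
\end{equation}
where primes denote $t$-derivatives. The value $k\in\mathbb Z_{\geq0}$ occurs with multiplicity $(-1)^{q/2-1}m_q(ik)$, where
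\[
m_q(\ka)=\frac2{(q-2)!}\prod_{j=0}^{q/2-2}(\ka^2+j^2).
\]
We work on the domain $\{\Re t<0\}\cup\{|\Im t|<\pi/2\}$, where $F$ is holomorphic. Put $p=-i\la$ and $\Lambda=|k|+|\la|$. Let $u_0$ and $u_\infty$ be the solutions with
\[
u_0\sim e^{kt}\quad(t\to-\infty),\qquad
u_\infty\sim F^{-1/4}\exp\Big(-p\int_{-\infty}^t\sqrt F\Big)\quad(t\to+\infty)
\]
for $k,p>0$, continued analytically in the parameters. The \emph{Jost function} and its logarithm are
\[
f(k,\la)=\frac{\big(\tfrac12p\sqrt{1+\mu V(0)}\big)^k}{\sqrt{2p/\pi}\;\Gamma(k+1)}\,(u_0'u_\infty-u_0u_\infty'),\qquad \ell=\log f .
\]
For $\mu=0$, \eqref{ode} is Bessel's equation and $f=1$. All our estimates will be uniform for bounded $\mu$. We treat the two ends of the $\mu$-integral in Remark~\ref{ends}.

\begin{definition}
A path is \emph{progressive} if $Q\neq0$ and $\Re(\sqrt Q\,dt)>0$ along it. We call $(k,\la,\mu)$ \emph{regular} if there is a progressive path which begins as a ray from $\Re t=-\infty$ with $\sqrt Q\to k$, and ends as a horizontal ray with $\sqrt Q\sim p\sqrt F$. If $k=0$, we ask that no zero of $F$ lie between the path and the real axis.
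\end{definition}

Note that a horizontal line is progressive if $Q\notin(-\infty,0]$ on it.

\begin{lemma}\label{wkb}
In a conic neighbourhood of a regular point, $f\neq0$ and $\ell=O(\langle k\rangle)$ for large $\Lambda$. Near a point with $k=0$ we assume here that $\Re k\geq0$, and then $\ell\to0$ for fixed $k$.
\end{lemma}

\begin{proof}
Away from $k=0$ this is the Liouville-Green theorem \cite[Chapter~6, \S11]{Ol}. The two solutions are recessive at the two ends of the path, and the error is $O(1/\Lambda)$. This is uniform as $\mu\to0$, since $F\approx Ez+\mu z^2$ on the final ray.

Near $k=0$, the equation is a small perturbation of Bessel's equation in the region $|\la^2F|\le C\langle k\rangle^2$. For bounded $k$ this gives $f\to1$. For large $k$, Bessel's equation is regular: use the line $pe^t>0$, displaced and tilted slightly if $k$ is nearly imaginary. Join this path to the given one where $|k|^2\ll|\la^2F|\ll|\la|^2$.
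\end{proof}

If one horizontal line is uniformly progressive for all large $|k/\la|$, the same proof gives $\ell=O(|k|^2)$ there for $|\la|\geq1$. We will also use the following consequence of Gronwall's inequality. Along any compact path, $|u|+|u'|/\Lambda$ grows by at most the factor
\begin{equation}\label{gronwall}
C_\ep\exp\Big(\int|\Re(\sqrt Q\,dt)|+\ep\Lambda\Big).
\end{equation}
This holds for every $\ep>0$, uniformly in a conic neighbourhood of the parameters.

Now let $\ka,\la>0$, and write $N=(e^{2\pi\ka}-1)^{-1}$. For $k=i\ka$ we have $u_\infty\sim\sqrt{\la/\ka}\,(\alpha e^{i\ka t}+\beta e^{-i\ka t})$ as $t\to-\infty$, where
\[
|\alpha|^2=(1+N)|f(-i\ka,\la)|^2,\qquad |\beta|^2=N|f(i\ka,\la)|^2 .
\]
The flux $\la^{-1}\Im(\bar u_\infty u_\infty')$ on the real axis is $|\alpha|^2-|\beta|^2=1$. Let $J(\ka,\la)$ be the flux on the upper side of $-1<z<0$. Then $J=e^{-\pi\ka}|\alpha|^2-e^{\pi\ka}|\beta|^2$, and so
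\begin{equation}\label{J}
|f(\pm i\ka,\la)|^2=1-e^{\pm\pi\ka}J(\ka,\la).
\end{equation}
Up to sign, $2i\la J$ is the Wronskian of $u_\infty(t+\frac{i\pi}2;\la)$ and $u_\infty(t-\frac{i\pi}2;e^{i\pi}\la)$. Thus $J$ is holomorphic in $\ka$ and $\log\la$. Put
\[
H(\nu,\mu)=\min\big(S,\tfrac12(\Sigma+\pi\nu)\big).
\]

\begin{lemma}\label{Jreal}
For every $\ep>0$, and for $\ka,\la>0$ with $\ka+\la\geq1$,
\[
|J(\ka,\la)|\le C_\ep\exp\big(-H(\ka/\la,\mu)\la+\ep(\ka+\la)\big).
\]
\end{lemma}

\begin{proof}
Let $\nu=\ka/\la$. At distant points of $\Omega$, the solution $u_\infty$ has size $e^{-\la\Im w}$. Apply \eqref{gronwall} along a level curve of $\Im w$ just below $h$. If $h>\pi\nu/2$, this curve reaches $(-1,0)$. Otherwise it tends to the origin, and a small arc then takes us to $(-1,0)$ at the cost of a factor $e^{\la(\pi\nu/2-h)}$. So $J$ decays at the rate $\min(2h,4h-\pi\nu)$, which is at least $H$ by Lemma~\ref{period}. Compactness gives uniformity for bounded $\nu$.

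For large $\nu$ it suffices to show that $|J|\le Ce^{\ep\ka/2}$. The term of $F$ containing $c$ is now negligible along the path. After rescaling $z$ we are left with the compact family $R/\nu^2=1+\tau z+(1-\tau)z^2$, $0\le\tau\le1$. Its strips have height at least $\pi\nu/4$, so the same path gives the bound.
\end{proof}

We also need $J$ for complex $\la$. The next lemma is proved in Appendix~\ref{app}.

\begin{lemma}\label{Jimag}
Suppose that $H(\nu_1,\mu_1)\le2.778$. Then for $(\nu,\mu)$ near $(\nu_1,\mu_1)$ and $|\la|\geq1$, we have $|J(\nu\la,\la)|\le Ce^{0.539|\la|}$ on $\arg\la=-90^\circ$ if $\mu_1>0$, and $|J(\nu\la,\la)|\le C$ on $\arg\la=-85^\circ$ if $\mu_1=0$.
\end{lemma}

On the sector $|\arg z|\le60^\circ$ we have $|V-z-a|\le c$. So one of the lines $\arg z=0,\pm60^\circ$ shows that
\begin{equation}\label{easy}
(k,\la,\mu)\text{ is regular if }\ k\geq0,\ \ -10^\circ\le\arg\la\le190^\circ,\ \ |\arg\mu|\le6^\circ .
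\end{equation}
Let $\mu\geq0$ and $\ka\in\R$. For some large $K$, it follows that $\ell(i\ka,\cdot)$ is holomorphic and $O(\langle\ka\rangle)$ on $\{\Im\la\geq0,\ |\la|\geq K\langle\ka\rangle\}$. Note that $\ell(-i\ka,\la)=\overline{\ell(i\ka,-\bar\la)}$. By \eqref{J} and Lemma~\ref{Jreal}, $\Re\ell=O(e^{-|\la|})$ on both real edges of this region. Extend $\ell$ to the lower half-plane by $-\overline{\ell(\bar\la)}$ and apply Cauchy's formula. For $p\geq2K\langle\ka\rangle$ we obtain
\begin{equation}\label{gevrey}
\Big|\ell(i\ka,\la)-\sum_{0<j<r}i\,c_j(\ka)\la^{-j}\Big|\le C^r\big(r!+\langle\ka\rangle^{r+1}\big)|\la|^{-r}.
\end{equation}
The $c_j$ are real, and $c_j(-\ka)=(-1)^{j+1}c_j(\ka)$.

\subsection{The trace formula}
For even $d\geq2$ put
\[
D_d(\ka,\mu)=\int_0^\infty\la^{d-1}\log|f(-i\ka,\la)|\,d\la-\pi N\,c_d(\ka).
\]

\begin{proposition}\label{trace}
For $\mu>0$,
\[
(-1)^{(q+d)/2}\,\Gamma(d/2)\int_{\R^q}a_{q+d}(1+\mu V)\,dx=\frac2\pi\int_0^\infty m_q(\ka)D_d(\ka,\mu)\,d\ka .
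\]
\end{proposition}

\begin{proof}
Let $\mathcal G(t)$ be the diagonal of the Green function of \eqref{ode}. For a function $\chi(t)$, put $T_\chi(k,p)=\int\chi\,(2p^2F\mathcal G-p\sqrt F)\,dt$. Differentiating the Wronskian gives $p\,\partial_p\ell=k+T_1$.

Let $\chi$ be $1$ near $-\infty$ and $0$ near $+\infty$. Form the sum of $T_\chi(k,p)$ over $k$ with multiplicities, taking the finite part at $k=\infty$. Up to a polynomial in $p$, this is $2p^2$ times the regularised trace of $\chi\,((1+\mu V)^{-1}\Delta+p^2)^{-1}$. So the coefficient of $p^{-d}$ in its expansion as $p\to\infty$ is $2\Gamma(d/2+1)\int\chi\,a_{q+d}$.

We write $T_\chi=p\,\partial_p\ell-k-T_{1-\chi}$ and use the Abel-Plana formula
\[
\sum_{k\geq0}\gamma(k)=\int_0^\infty\gamma(k)\,dk+i\int_0^\infty N\,\big(\gamma(i\ka)-\gamma(-i\ka)\big)\,d\ka\qquad(\gamma(0)=0).
\]
We bend the last two contours into $\Re k>0$ beyond $|k|=p/(2K)$; those parts are exponentially small. We need expansions only of $\ell$, rather than of $p\,\partial_p\ell$, since we may first integrate from $p$ to $2p$ against $dp/p$.

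The Liouville-Green expansion of $T_{1-\chi}$ is uniform in $(k,p)$. Its terms are even in $k$ and homogeneous of odd degree. So they put only odd powers of $p$ into the last integral. Their contribution to the coefficient of $p^{-d}$ in the first integral is $O(\int(1-\chi)F^{-d/2}dt)$, which tends to zero as $\chi\to1$. Hence $-\Gamma(d/2)\int a_{q+d}$ is the coefficient of $p^{-d}$ that $\ell$ contributes to the two integrals.

By \eqref{gevrey}, the last integral contributes $2(-1)^{q/2}\int m_qNc_d\,d\ka$. For the first, fix $k,p>0$. The function $\xi\mapsto f(\xi k,i\xi p)$ has no zeros in $\Re\xi\geq0$, by Green's identity. It has a nonzero limit at $0$, and its logarithm is $O(|\xi|)$ at infinity. So Poisson's formula gives
\[
\ell(k,ip)=\ell_0(k,p)+\frac2\pi\int_0^\infty\frac{\log|f(-i\xi k,\xi p)|}{1+\xi^2}\,d\xi ,
\]
where $\ell_0$ is homogeneous of degree one. The numerator decays exponentially in $\xi(k+p)$, by \eqref{J} and Lemma~\ref{Jreal}. Expanding $(1+\xi^2)^{-1}$ therefore gives an expansion into homogeneous terms which we may integrate in $k$. The coefficient of $p^{-d}$ is
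\[
-(-1)^{(q+d)/2}\,\frac2\pi\iint m_q(\ka)\,\la^{d-1}\log|f(-i\ka,\la)|\,d\la\,d\ka .
\]
Adding the two contributions proves the formula.
\end{proof}

\section{The generating function}\label{gen}

By \eqref{z0}, we may fix $\Theta$ slightly larger than $\pi$ and $S'$ slightly smaller than $S$ so that $s_0=\Theta\sqrt{-z_0}$ satisfies
\begin{equation}\label{s0}
|s_0|<S',\qquad \Re s_0<2.777,\qquad \Im s_0<-0.541 .
\end{equation}
Put $m(\ka)=\ka\sinh((2\pi-\Theta)\ka)$. For $0<\alpha<\pi$ we have the classical expansion
\[
\cosh\alpha\ka=1+\tfrac12\sum_{q=4,6,\ldots}m_q(\ka)\,\big(2\sin\tfrac\alpha2\big)^{q-2}.
\]
Differentiating in $\alpha$ shows that $m$ is a positive combination of the $m_q$. Define
\[
G_\mu(s)=\sum_{d=2,4,\ldots}\frac{s^{d-1}}{(d-1)!}\int_0^\infty m(\ka)D_d(\ka,\mu)\,d\ka,\qquad
G(s)=\int_0^\infty G_\mu(s)\,\frac{d\mu}\mu .
\]
The series converges near $0$, by Lemma~\ref{Jreal} and \eqref{gevrey}.

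\begin{remark}\label{ends}
We will split $G_\mu$ into several pieces. The following observations apply to each piece and justify the integration in $\mu$.

For $\mu\geq1$ we may absorb $\sqrt\mu$ into $\la$. Lemma~\ref{Jreal} and \eqref{gevrey} hold for the compact family $z(V+1/\mu)$, with a smaller positive constant in place of $S$. So each piece has the form $\mu^{-1/2}\widetilde G(\mu^{-1/2}s)$, with $\widetilde G$ holomorphic and bounded in a fixed disc. Large values of $\mu$ therefore contribute a function holomorphic in $|s|<S$.

For small $\mu$, compare \eqref{ode} with Bessel's equation on $z\le\mu^{-1/4}$, and use the Liouville-Green approximation beyond. For $k\in i\R$ and $\Im\la\geq0$ this gives $f=1+O(\mu^{1/8}|\la|^{-C}e^{C\Lambda})$ whenever the error is small. Our integrands decay exponentially in $\Lambda$ for small $s$. So near $s=0$ each piece is $O(\mu^\delta)$ for some $\delta>0$. By the two-constants theorem this persists, locally and with a smaller $\delta$, under any analytic continuation that is bounded uniformly in $\mu$.
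\end{remark}

In particular, by Proposition~\ref{trace}, the coefficient of $s^{d-1}$ in $G$ is a convergent sum of positive multiples of the $I_{q,d}$.

\subsection{Continuation along the real axis}
We begin with a family of regular points.

\begin{lemma}\label{turn}
Let $\mu\geq0$ be bounded. Suppose that $\zeta_*>\pi/S$, or that $|\zeta_*|$ is large and $\Im\zeta_*\geq0$. Then for all $\zeta$ in a complex neighbourhood of $\zeta_*$, and all $\ka$ with $0\le\arg\ka<\pi/2$, the point $(i\ka,\zeta\ka,\mu)$ is regular.
\end{lemma}

\begin{proof}
Suppose first that $\zeta=\zeta_*>\pi/S$. Then $\nu=1/\zeta$ satisfies $h>\pi\nu/2$, by Lemma~\ref{period}. Take $\Omega$ from Lemma~\ref{strip}, together with its successive reflections in the real $z$-axis. Normalise $w$ so that $w(z_1)=0$. The half-plane $\Re w<0$ then covers a punctured neighbourhood of $z=0$, with $z_1$ on its boundary. Continuing clockwise round $z_1$, we cross $\arg w=0$ and enter a strip $-\delta<\Im w<0$. The left end of this strip is the end $z\to+\infty$ of $\Omega$.

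A direction is progressive if $-\pi-\arg\ka<\arg dw<-\arg\ka$. Come from infinity in $\Re w<0$ along a steep descending line which passes just to the right of $0$. On reaching depth $\delta/2$, move to the left while descending slowly. At large $|z|$, join a ray $\arg z=\text{const}$. This path is progressive, and $\sqrt Q$ has the required behaviour at both ends.

Only the slope of the first part depends on $\arg\ka$. The rest is strictly progressive for $0\le\arg\ka\le\pi/2$, and so survives a small change in $\zeta$ and $\mu$. The half-plane also survives, since $z_1$ is simple and the residue at $z=0$ of $\sqrt{1+\zeta^2F}\,dt$ does not depend on $\zeta$ or $\mu$.

For large $|\zeta_*|$, translate $t$ by $\log\zeta$. Near its turning point the equation is then close to Bessel's, and we use the same path. Where $1\ll|\zeta^2F|\ll|\zeta|^2$, we join the line used in \eqref{easy}.
\end{proof}

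\begin{proposition}\label{real}
The function $G$ continues analytically to a neighbourhood of $[0,S')$.
\end{proposition}

\begin{proof}
Put $\zeta_1=\pi/S'$ and $\la_1=\zeta_1\max(\ka,\ka_0)$, with $\ka_0$ large. For $\la\geq\la_1$, Lemma~\ref{Jreal} shows that $e^{\pi\ka}J$ is small. Let $\Gamma$ run along the real axis from $\la_1$ to a point beyond $K\langle\ka\rangle$, round an upper semicircle, and along the real axis to $-\la_1$. Letting the semicircle tend to infinity, we find that
\begin{align*}
D_d={}&N\Re\int_\Gamma\la^{d-1}\ell(i\ka,\la)\,d\la+\int_0^{\la_1}\la^{d-1}\log|f(-i\ka,\la)|\,d\la\\
&+\int_{\la_1}^\infty\la^{d-1}\big((1+N)\log|f(-i\ka,\la)|-N\log|f(i\ka,\la)|\big)\,d\la .
\end{align*}
By \eqref{J}, the terms linear in $J$ cancel in the last bracket, which is therefore $O((1+N)J^2)$. Now multiply by $m(\ka)$. By lemmas~\ref{period} and \ref{Jreal}, for large $\ka+\la$ the last two integrands become
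\[
O\big(\la^{d-1}\exp(-(\Theta-\pi)\ka-S'\la+\ep(\ka+\la))\big).
\]
So they contribute a function holomorphic in $|s|<S'$. The range $\ka\le\ka_0$ of the first term contributes an entire function. Putting $\la=\zeta\ka$, it remains to continue
\begin{equation}\label{lap}
\int_{\Gamma'}d\zeta\int_{\ka_0}^\infty \ka\,m(\ka)N(\ka)\,e^{\pm s\zeta\ka}\,\ell(i\ka,\zeta\ka)\,d\ka ,
\end{equation}
where $\Gamma'$ is a fixed contour from $\zeta_1$ to $-\zeta_1$. Note that $mN\sim\frac12\ka e^{-\Theta\ka}$.

For $\zeta$ in the open second quadrant we have $\Im Q>0$ on the real $t$-axis, so these points are regular. We may thus let $\Gamma'$ return to $-\zeta_1$ vertically. Then $\Re\zeta\geq-\zeta_1$ on $\Gamma'$, and \eqref{lap} with the lower sign converges near $[0,S')$. With the upper sign, so does the part where $\Re\zeta\le0$.

By Lemma~\ref{turn}, we may push the remaining part of $\Gamma'$ into $\Im\zeta>0$, except at its initial point $\zeta_1$. By the same lemma, we may then rotate the $\ka$-contour to any angle $\beta<\pi/2$, at the cost of an entire function. The integrand now decays at the rate
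\[
(\Theta-s\Re\zeta)\cos\beta+s\Im\zeta\,\sin\beta .
\]
Let $0\le s\le S'$. Where $\Theta-s\Re\zeta\le0$, the quantity $s\Im\zeta$ has a positive lower bound, since $S'\zeta_1<\Theta$. So the rate is positive throughout if $\beta$ is close to $\pi/2$.
\end{proof}

\subsection{The complex singularity}

\begin{proposition}\label{sing}
The function $G$ is not holomorphic in the disc $|s|<S'$.
\end{proposition}

\begin{proof}
Let $\sigma$ be the path consisting of the segments from $0$ to $i\Im s_0$ and from there to $s_0$. It lies in the disc. By \eqref{J} and Lemma~\ref{Jreal}, $G$ is the sum of a function holomorphic in the disc and the two functions
\begin{align*}
G^J(s)&=-\frac12\int\frac{d\mu}\mu\iint_{\ka+\la\geq1}m(\ka)\,e^{-\pi\ka}J(\ka,\la)\sinh(s\la)\,d\ka\,d\la,\\
G^c(s)&=-\pi\int\frac{d\mu}\mu\sum_{d=2,4,\ldots}\frac{s^{d-1}}{(d-1)!}\int_0^\infty mN\,c_d\,d\ka .
\end{align*}
We show that $G^J$ continues analytically along all of $\sigma$, while $G^c$ blows up at its endpoint.

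\smallskip
\emph{The function $G^J$.} Use $\nu=\ka/\la$ and $\la$ as coordinates. The parameters with $H\geq2.778$ give an integral that converges near $\sigma$, by \eqref{s0}. For the others, the integral converges when $|\Re s|<S/2$, and only the term with $e^{s\la}$ needs to be continued. The function $J(\nu\la,\la)$ is of exponential type, and $m(\ka)e^{-\pi\ka}=O(|\ka|)$ for $\Re\ka\geq0$. By the Phragm\'en-Lindel\"of principle we may rotate $\la$ to the ray in Lemma~\ref{Jimag}. By \eqref{s0}, the rotated integral converges near the horizontal part of $\sigma$, including $s_0$.

\smallskip
\emph{An integral for $G^c$.} Let
\[
\mathcal R_\mu(\la)=\int_0^\infty mN\,\ell(i\ka,\la)\,d\ka-\int_0^\infty mN\,\ell(-i\ka,\la)\,d\ka .
\]
Here the contours are rotated so that $k=\pm i\ka$ runs along a ray just above, respectively just below, the positive axis. By \eqref{easy}, $\mathcal R_\mu$ is holomorphic and bounded for large $\la$ with $-10^\circ\le\arg\la\le190^\circ$, and for $|\arg\mu|<6^\circ$. For real $\mu$, \eqref{gevrey} gives it the Gevrey expansion $2i\sum_{d}\la^{-d}\int mNc_d\,d\ka$, with $d$ even. Let
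\begin{equation}\label{borel}
B_\mu(s)=\frac1{2\pi i}\int e^{s\la}\,\mathcal R_\mu(\la)\,d\la ,
\end{equation}
integrated along the boundary of the truncated sector. This converges for $|\arg s+90^\circ|<10^\circ$. By the Borel-Watson theorem, $G^c$ is a nonzero constant multiple of $\int B_\mu\,d\mu/\mu$ for small $s$ in this range.

We now rotate the $\mu$-contour to the ray through $\mu_0$. At both ends the bounds of Remark~\ref{ends} pass to complex $\mu$, by the two-constants theorem in $\mu$ or $1/\mu$. Write $\mu=e^y\mu_0$ with $y\in[-\infty,\infty]$, rescaling $\la$ for large $y$ as before.

\smallskip
\emph{Widening the sector.} Let $k\geq0$ and $\arg\la=-\theta'/2$, with $0\le\theta'\le\theta$. On the line $\arg z=\theta'$,
\[
Q=k^2-|\la^2z|\,(1+e^y\mu_0V(z)).
\]
By Lemma~\ref{ray}, $\Im Q<0$ except at $z=z_0$. So these points are regular if $\theta'<\theta$. (For $\mu=0$, and for large $|k/\la|$, use a slightly higher line.) Turning the lower ray in \eqref{borel} towards $\arg\la=-\theta/2$ therefore continues $G^c$ to $-100^\circ<\arg s<\arg s_0$. This sector contains $\sigma$ apart from its endpoints.

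Now let $\theta'=\theta$, and put $z=z_0e^{2\tau}$ and $\rho=\la\sqrt{z_0}>0$. Then
\[
Q=k^2-\rho^2P,\qquad P=e^{2\tau}(1+e^y\mu_0V),\qquad P(0)=1,\qquad P'(0)=2(1-e^y).
\]
The function $\Re\int\sqrt Q\,d\tau$ is still strictly increasing for real $\tau$. If $Q(0)\neq0$, a small deformation near $0$ makes the line progressive. If $Q$ has a simple zero at $0$, then so does a small detour on the side where $\Im Q<0$. So the only point which may fail to be regular is $k=\rho$, $y=0$. For $|y|\geq y_0>0$ we can therefore turn the ray beyond $-\theta/2$. These values of $y$ contribute a function holomorphic near $s_0$.

\smallskip
\emph{The double turning point.} Near $\tau=y=0$ we have $P=1-2y\tau-\beta^2\tau^2+O(|(\tau,y)|^3)$. By Lemma~\ref{ray}, we may take $\Re\beta>0$ and $\Im\beta<0$. The critical value of $\sqrt P$ is
\[
v(y)=1+\frac{y^2}{2\beta^2}+O(y^3).
\]
Let $k/\rho$ be near $1$, and let $y$ and $\arg\rho\geq0$ be small. There is a local coordinate $\xi\approx\sqrt\beta\,\tau$, holomorphic in the parameters, in which $Q\,d\tau^2=\rho^2(\xi^2-A)\,d\xi^2$; see \cite{HM}. Here
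\[
A=-\frac2\beta\Big(\frac k\rho-v(y)\Big)\Big(1+O\big(|k/\rho-1|+|y|\big)\Big).
\]
On a fixed small interval $[-\delta,\delta]$, a Liouville transformation turns \eqref{ode} into
\[
-u_{\xi\xi}+(\rho^2\xi^2+O(1))\,u=\rho^2A\,u .
\]
Since $|\arg\sqrt\beta|<\pi/4$, the two halves of our line give progressive paths to $\xi=\mp\delta$. So at these points $u_0$ and $u_\infty$ have logarithmic derivatives $\pm\rho\sqrt{\delta^2-A}\,(1+o(1))$. The zeros of $f$ are thus the eigenvalues of a bounded perturbation of the harmonic oscillator, with boundary conditions whose effect is exponentially small. They are simple and are given by $\rho A=2j+1+O(1/\rho)$, $j=0,1,\ldots$; compare \cite{Hi}. That is,
\begin{equation}\label{zeros}
k_j=\rho\,v(y)-\beta\,(j+\tfrac12)\Big(1+O\big(|y|+(j+1)/|\rho|\big)\Big).
\end{equation}
In particular, $\Im k_j\geq\delta'(1+j+|\rho|y^2)$ for some $\delta'>0$. Away from these zeros, $\partial_k\ell$ is polynomially bounded.

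The upper contour in $\mathcal R_\mu$ passes below the $k_j$. Integrate by parts on its portion near $k=\rho$, and raise that portion to height $\ep|\rho|$, crossing between two zeros. We obtain the residues at the $k_j$ together with a remainder which is $O(1)$, by Lemma~\ref{wkb}. Hence $\mathcal R_\mu$ is polynomially bounded up to $\arg\rho=0$, and we may take $\rho>0$ as the lower ray in \eqref{borel}.

We have $mN=\frac12\ka\sum_\alpha\pm e^{-\alpha\ka}$, where $\alpha$ runs over the numbers $2\pi r\mp(2\pi-\Theta)$, $r\geq1$. The least of these is $\Theta$. Put $y=\rho^{-1/2}Y$. Then \eqref{zeros} and dominated convergence give
\[
\int_{-y_0}^{y_0}\mathcal R_\mu\,dy=\rho^{1/2}\Big(\sum_\alpha C_\alpha e^{i\alpha\rho}+o(1)\Big),\qquad \sum_\alpha|C_\alpha|<\infty .
\]
The coefficient $C_\Theta$ is a nonzero multiple of
\[
\sum_{j\geq0}e^{-i\Theta\beta(j+1/2)}\int_\R e^{i\Theta Y^2/(2\beta^2)}\,dY .
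\]
Both factors converge absolutely, and neither is zero. Finally, $s\la=-i\Theta\rho\,s/s_0$, and $\sigma$ meets the ray $\arg s=\arg s_0$ transversally. So the term with $\alpha=\Theta$ contributes a nonzero multiple of $(s-s_0)^{-3/2}$ to $G^c$, and all other terms are $o(|s-s_0|^{-3/2})$ along $\sigma$. Thus $G^c$ is unbounded on $\sigma$.
\end{proof}

\begin{proof}[Proof of theorems~\ref{sign} and \ref{main}]
Suppose that $I_{q,d}\geq0$ for all $q$ and all large $d$. Then all but finitely many Taylor coefficients of $G$ are nonnegative. Pringsheim's theorem \cite[\S7.21]{Ti} says that such a series is singular at the positive point of its circle of convergence. By Proposition~\ref{real}, the radius of convergence is then at least $S'$. This contradicts Proposition~\ref{sing}, and so Theorem~\ref{sign} holds. Theorem~\ref{main} now follows from Proposition~\ref{reduction}.
\end{proof}

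Corollary~\ref{cor} is immediate, since the metrics $g_j^\pm$ have the same volume and agree near $\partial M$.

\section{Final remarks}

Our argument is not effective. It gives infinitely many dimensions, but it names none of them, and it does not show that the conjecture fails in every large even dimension. The case $n=8$ remains open.

The margin in \eqref{z0} is small, and this is inherent in the family \eqref{V}. The proof of Lemma~\ref{period} requires $\pi^2a\le8$. As $c$ varies, the least value of $|z_0|^2$ for a complex zero is $a-a^2/4$, and this is less than $a^2$ exactly when $a>4/5$. The two conditions are compatible because $\pi^2<10$.

The sharp inequality of Beckner \cite{Be} for the $Q$-curvature functional on the sphere holds in every dimension. In dimensions $4$ and $6$, the proofs in \cite{BCY,Br} write the log-determinant as a multiple of that functional plus local terms which are also extremised by the round metric. Theorem~\ref{main} shows that the local terms cannot behave in this way in general. It places no restriction on the variational problems attached to the $Q$- and $T$-curvatures themselves.

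\appendix

\section{Proof of Lemma~\ref{Jimag}}\label{app}

We drop the subscripts on $\nu_1$ and $\mu_1$. Since $\Sigma\geq S$, the hypothesis gives $\nu<0.87$. Since $J$ is real for real arguments, we may replace $\la$ by $\bar\la$.

If $\mu=0$, choose a point of $(-1,-\nu^2)$. For $|\arg\la|<90^\circ$, both Bessel solutions in the Wronskian defining $J$ reach it from infinity along progressive paths, one on each side of $-1$. Both are exponentially small there. This persists for nearby parameters.

Now let $\mu>0$ and $\la=ip$ with $p>0$, so that $Q=p^2R$. The first solution is recessive at $z=+\infty$. Carry it through $\Omega$ to $z_1$, with $\Re w$ decreasing. The second is recessive at $z=-\infty$. Carry it along the negative axis to $z_1$, passing below $-1$ on a small semicircle. By \eqref{gronwall}, $|J|\le Ce^{(L+\ep)p}$, where
\[
L=\frac\pi2\sqrt{c\mu}+\lim_{Z\to\infty}\Big(\mathrm{p.v.}\!\int_{z_1}^Z\sqrt R\,\frac{dz}{2z}+\int_{-Z}^{z_1}\sqrt{R_+}\,\frac{dz}{2|z|}-\sqrt\mu\,Z\Big).
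\]
The first term comes from the semicircle. It suffices to show that either $H>2.778$ or $L<0.539$.

\smallskip
\emph{An upper bound for $L$.} Suppose that $\nu^2\le\ph(X)$, where $X<1$ and $E>2\mu X$. We vary $c$ from $0$ to its actual value. Throughout, $z_1\geq-X$, and $R\geq(E-2\mu X)(z-z_1)$ for $z\geq z_1$. When $c=0$ the limit above is zero, by Cauchy's theorem in the upper half-plane. As $c$ increases, the second integral does not increase. The first has derivative $\frac\mu4\int_{z_1}^\infty(1+z)^{-2}R^{-1/2}dz$. Hence
\begin{equation}\label{L}
L\le\frac\pi2\sqrt{c\mu}+\frac{\pi c\mu}{8(1-X)^{3/2}\sqrt{E-2\mu X}} .
\end{equation}
The right-hand side increases with $\mu$.

We need one refinement. Suppose that $X=0.15$ and $2.1\le\mu\le2.32$. For $x\geq3/2$ we then have $R(-x)\geq0$ and $\nu^2-\ph(x)\le\mu x(x-1)$. So the second integral decreases by at least
\[
\frac{c\sqrt\mu}4\int_{3/2}^\infty\frac{dx}{(x-1)^{5/2}x^{1/2}}=\frac{c\sqrt\mu}3 .
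\]
We may subtract this from \eqref{L}, and the result still increases with $\mu$.

\smallskip
\emph{A lower bound for $H$.} Let $\mu\geq\mu_*\geq1$ and $\nu\geq\nu_*$, where $\nu_*<1$ and
\begin{equation}\label{cond}
\tfrac23-0.3318\,\mu_*-\tfrac49\nu_*^2\le0 .
\end{equation}
Then $E\le2\mu$, so the integrand in \eqref{Sigma} is nonnegative. By \eqref{cond}, its second root vanishes for $x\le2/3$. Now use $(1-x)^{-2}\geq27x/4$, and put $E_*=1+a\mu_*$, $\mu'=0.676\,\mu_*$, and $U(x)=E_*x-\mu'x^2-\nu_*^2$. We obtain
\begin{align}
\Sigma+\pi\nu-\frac{\pi E}{2\sqrt\mu}&\geq\pi\nu_*+\int_0^{2/3}\sqrt{U_+}\,\frac{dx}x\notag\\
&=\sqrt{U(\tfrac23)}+\frac{E_*}{2\sqrt{\mu'}}\arccos\frac{E_*-\frac43\mu'}{D}+\nu_*\arccos\frac{E_*-3\nu_*^2}{D},\label{Hlow}
\end{align}
where $D^2=E_*^2-4\mu'\nu_*^2$. Here we have used that the middle expression is nondecreasing in both $\mu_*$ and $\nu_*$. Note also that $\pi E/(2\sqrt\mu)$ is at least $S$, and increases for $\mu\geq1/a$.

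\smallskip
\emph{Conclusion.} Put $X_0=0$, and let $X_i$ and $\mu_*$ be as in the following table.
\[
\begin{array}{c|cccccc}
i&1&2&3&4&5&6\\\hline
X_i&0.15&0.35&0.55&0.67&0.72&0.76\\
\mu_*&2.32&1.90&1.45&1.10&0.93&0.60\\
L\le&0.538&0.537&0.534&0.531&0.517&0.394\\
H\geq&2.780&2.780&2.780&2.790&2.780&2.780
\end{array}
\]
Since $\ph(0.76)\geq0.76>\nu^2$, there is an $i$ with $\ph(X_{i-1})\le\nu^2\le\ph(X_i)$.

If $\mu\le\mu_*$, then \eqref{L} with $X=X_i$ gives the stated bound on $L$. For $i=1$ we use \eqref{L} up to $\mu=2.1$ and its refinement beyond.

If $\mu\geq\mu_*$, put $\nu_*^2=X_{i-1}(1+\mu_*(a-X_{i-1}))$. Then $\nu\geq\nu_*$. For $i\le4$, condition \eqref{cond} holds, and \eqref{Hlow} gives the stated bound on $H$. For $i=5,6$, the bound follows from $\Sigma+\pi\nu\geq S+\pi\nu_*$. \qed

\end{document}
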